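# Non-linearity is classical: geometric stability theory in continuous logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a stable continuous theory, every regular type that is not locally modular is non-orthogonal to a discrete one. A continuous theory of finite U-rank is one-based or interprets a classical strongly minimal set that is not locally modular. An essentially continuous minimal type is trivial or comes from a locally compact abelian group, and we determine exactly which vector space geometries occur. We also prove the Hrushovski–Pillay theorem in continuous logic, describe superstable one-based expansions of discrete abelian groups, and classify the finite rank continuous expansions of $(\mathbb Z,+)$.

## Introduction

Chavarria and Pillay [CP] ask what the continuous analogue of a one-based group is. They prove that an abelian structure with a homomorphism to a compact group has pp-elimination and is stable. They ask for a converse (Problem 2.21) and for the stable continuous expansions of $(\mathbb Z,+)$ (Problem 2.20). Behind both problems is a broader question: which new geometries does continuous logic bring to stability theory?

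**Previous results.** In classical logic, Hrushovski and Pillay described one-based groups [HP]. Hrushovski showed that non-trivial locally modular types come from groups [Hr1]. Buechler showed that weakly minimal types are locally modular or have Morley rank one [Bu]. Zilber's trichotomy fails in general [Hr2]. Palacín and Sklinos showed that $(\mathbb Z,+)$ has no proper classical expansion of finite U-rank [PS]; see also [CoP].

In continuous logic, Ben Yaacov developed the basic theory of stable groups [BY1, BY2], and Chavarria extended pp-elimination to groups with length functions [Ch]. Hanson [Ha] developed strongly minimal sets and characterized strongly minimal groups. He characterized the inherently non-discrete strongly minimal theories by the presence of non-compact connected components, and asked which pregeometries they can have. To my knowledge, no dichotomy theorem, group existence theorem or converse to [CP] was known in continuous logic.

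**New results.** U-rank is the foundation rank of forking. A stable theory has *finite rank* if all finite real tuples have finite U-rank. A type is *minimal* if it is stationary of rank one, and *discrete* if its realizations form a uniformly discrete set. A minimal type is *essentially continuous* if it is orthogonal to every discrete minimal type. Parameters and imaginaries are allowed throughout.

**Theorem A.** *Let $T$ be a stable continuous theory.*

1. *Every regular type that is not locally modular is non-orthogonal to a discrete regular type.*
2. *Suppose $T$ has finite rank. Every minimal type that is not locally modular is non-orthogonal to a discrete strongly minimal definable set, whose induced structure is classical. If there is no such type, $T$ is one-based.*

The last assertion needs the rank hypothesis, as Hilbert spaces show.

**Theorem B.** *An essentially continuous minimal type $p$ in a stable theory is locally modular. If $p$ is not trivial, it is non-orthogonal to the generic type of a type-definable abelian group $G$ of rank one such that:*

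- *$G$ is locally compact, with identity component $\mathbb R^n\times K$, where $n\ge1$ and $K$ is compact;*
- *modulo algebraic elements, dependence in $G$ is linear dependence over a division ring $D\subseteq M_n(\mathbb R)$.*

*Conversely, every such $D$ occurs in an essentially continuous strongly minimal theory. These are exactly the division rings of characteristic zero and cardinality at most $2^{\aleph_0}$ that are finite-dimensional over their centre.*

Thus Zilber's trichotomy holds for essentially continuous types, and the field case does not occur. This determines, up to localization, the geometries Hanson asked about.

An *LCA structure* is an abelian group $A$, with the discrete metric and all elements named, together with a family of homomorphisms $\pi:A^{n_\pi}\to L_\pi$ to locally compact abelian groups. Its predicates are the functions $\psi\circ\pi$ for $\psi\in C_0(L_\pi)$. Discrete targets give classical abelian structures. Adding a compact target gives the structures of [CP].

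**Theorem C.**

1. *A $\emptyset$-type-definable group $G$ in a stable continuous theory is one-based if and only if every global type in every $G^n$ is the generic type of a coset of a connected subgroup type-definable over $\operatorname{acl}(\emptyset)$. In that case $G^{00}$ is abelian. If also $G$ is a sort with the discrete metric, it has a definable abelian subgroup of finite index.*
2. *Every LCA structure is stable and one-based.*
3. *Every superstable one-based expansion of a discrete abelian group by real-valued predicates is, after naming its elements, interdefinable with an LCA structure.*
4. *Compact targets do not suffice for one-based groups. The LCA structure on $\mathbb Z^2$ given by $(m,n)\mapsto m+n\sqrt2\in\mathbb R$ is not a reduct of any structure of the kind studied in [CP].*

So the converse proposed in Problem 2.21 fails as stated. In the superstable case it holds with "locally compact" in place of "compact".

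Let $\mathcal Z$ be the LCA structure on $\mathbb Z$ given by all real linear forms $\mathbb Z^n\to\mathbb R$.

**Theorem D.** *An expansion of $(\mathbb Z,+)$, with the discrete metric, by bounded real-valued predicates is stable of finite rank if and only if it is a reduct of $\mathcal Z$. It then has rank one. For bounded $f:\mathbb Z\to\mathbb R$, the structure $(\mathbb Z,+,f)$ is stable of finite rank exactly when $f$ is the sum of an almost periodic function and a function tending to zero.*

This solves Problem 2.20 in finite rank. I make no claim about infinite rank.

The key step is Lemma 2.2. On a plane curve that moves in a large family, dependence is closed as well as open, so the quotient by dependence is discrete. That non-modularity forces definability is a classical theme [Bu, BHHL]. Other adaptations of classical arguments are credited where they occur.

## 1. Preliminaries

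We work in a monster model of a stable continuous theory, with imaginaries. "Formula" means definable predicate, and tuples may be infinite. A set is *open* or *closed* over $A$ if it corresponds to an open or closed set of types over $A$. Existential quantification over a sort preserves both properties. Compactness of a subset of a sort refers to the metric.

We write $\perp$ for independence and $\operatorname{Cb}(a/B)$ for the canonical base of $\operatorname{stp}(a/B)$. For a discrete metric, superstability means that finite tuples have no infinite forking chains. We use the following standard facts [BBHU, BU, BY1].

**(F1)** The usual forking calculus holds. Strong types are stationary and definable, and a canonical base lies in the definable closure of a Morley sequence. Lascar's equality for finite U-ranks follows as usual.

**(F2)** For $A\subseteq B$, the types over $B$ that do not fork over $A$ form a closed set. If $r\in S(A)$ is stationary, the condition $x\models r|Ay$ is closed in $(x,y)$ over $A$. If $a\perp_MB$ with $M$ a model, every set open over $MB$ and containing $a$ meets $M$.

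**(F3)** A closed subset of a sort with boundedly many elements is compact. Compact sets have canonical parameters.

**(F4)** A type-definable group $G$ has a smallest type-definable subgroup $G^{00}$ of bounded index. We call $G$ *connected* if $G=G^{00}$. The global generic types form a compact set on which $G$ acts transitively, with one in each coset of $G^{00}$. They do not fork over the parameters of $G$. The stabilizer of a global type is type-definable over any set over which $G$ and the type are defined.

**Lemma 1.1.** *Let $X$ be closed, and let $\rho$ be a formula that is a pseudometric on $X$.*

(a) *There is a definable map $f$ to an imaginary sort such that, on $X$, $f(x)=f(y)$ if and only if $\rho(x,y)=0$.*

(b) *If $\rho$ is $\{0,1\}$-valued on $X$, we can choose $f$ and an open $V\supseteq X$ so that the metric on $f(V)$ is $\{0,1\}$-valued.*

*Proof.* (a) Extend the relation $\rho=0$ by equality outside $X$, obtaining a closed equivalence relation $E$. The quotient of the space of 2-types by $E\times E$ is compact Hausdorff. By Tietze's theorem, $\rho|X^2$ extends to an $E$-invariant formula $\varphi$. Let $f(x)$ be the canonical parameter of $\varphi(\cdot,x)$.

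(b) Compose $\rho$ with a connective that is $0$ near $0$ and $1$ near $1$. By compactness, it is now a $\{0,1\}$-valued pseudometric on some open $V_0\supseteq X$. Choose a $[0,1]$-valued formula $\chi$ that vanishes outside $V_0$ and equals $1$ on an open $V\supseteq X$. Let $f(x)$ be the canonical parameter of $z\mapsto\chi(z)\rho(z,x)$. Then $d(fx,fy)=\rho(x,y)$ on $V$. ∎

Call $a$ *one-based over $A$* if $\operatorname{Cb}(\bar a/B)\subseteq\operatorname{acl}(A\bar a)$ for every $B\supseteq A$ and every tuple $\bar a$ of realizations of $\operatorname{stp}(a/A)$. A group or theory is one-based if all its elements are one-based over $\emptyset$. The next lemma is known classically [Pi, Wa], and its proof uses only (F1).

**Lemma 1.2.**

(a) *One-basedness of $a$ over $A$ is preserved by enlarging $A$ and by passing to tuples from $\operatorname{acl}(Aa)$. If $a\perp_AA'$ and $a$ is one-based over $AA'$, then it is one-based over $A$.*

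(b) *If $a$ is one-based over $A$ and $b$ is one-based over $Aa$, then $ab$ is one-based over $A$.*

(c) *If all minimal types are one-based, so are all tuples of finite rank.*

*Proof.* (a) Enlarging $A$ is immediate. If $\bar a'\subseteq\operatorname{acl}(A\bar a)$, we may assume $\bar a\perp_{A\bar a'}B$. Then
$$\operatorname{Cb}(\bar a/B)\subseteq\operatorname{acl}(A\bar a)\cap\operatorname{acl}(B)\subseteq\operatorname{acl}(A\bar a'),$$
which gives the second claim. For the last, we may assume $\bar aB\perp_AA'$. Then $\operatorname{Cb}(\bar a/B)$ lies in $\operatorname{acl}(AA'\bar a)\cap\operatorname{acl}(B\bar a)=\operatorname{acl}(A\bar a)$.

(b) First suppose that $b$ is one-based over $A$. The hypotheses pass to tuples of realizations, so it suffices to consider $c=\operatorname{Cb}(ab/B)$. Enlarge $A$ to $\operatorname{acl}(Aab)\cap\operatorname{acl}(B)$, so that $a\perp_AB$.

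Take a Morley sequence $(a_ib_i)$ in $\operatorname{stp}(ab/B)$. Then $c\subseteq\operatorname{dcl}((a_ib_i))$ and $c\perp_A(a_i)$, while $(b_i)$ is one-based over $A(a_i)$. By (a), $c$ is one-based over $A$. Thus $\operatorname{Cb}(c/Aab)\subseteq A$, and so $ab\perp_AB$, as required.

By finite character, any concatenation of tuples one-based over a set is therefore one-based over it. With this fact, the same argument proves the general case.

(c) Induct on $n=U(a/A)>0$. Choose $B\supseteq A$ with $U(a/B)=n-1$ and put $c=\operatorname{Cb}(a/B)$. It is algebraic over $A$ and a finite part of a Morley sequence, so it has finite positive rank over $A$. Choose $C\supseteq A$ with $U(c/C)=1$ and $C\perp_{Ac}a$. Then $\operatorname{Cb}(a/Cc)=c\not\subseteq\operatorname{acl}(C)$. Hence $U(a/C)=n$, that is, $a\perp_AC$.

Let $a'=\operatorname{Cb}(Cc/Aa)$, and take a Morley sequence $(C_ic_i)$ in $\operatorname{stp}(Cc/Aa)$. Then $a'$ is one-based over $(C_i)$ and independent from it over $A$. So $a'$ is one-based over $A$. It lies in $\operatorname{acl}(Aa)$ but not in $\operatorname{acl}(A)$, so $U(a/Aa')<n$. Apply induction and (b). ∎

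## 2. The dichotomy for regular types

Let $p$ be regular over an algebraically closed set, which we name, and let $P$ be its set of realizations. For any small set $X$ put
$$\operatorname{cl}(X)=\{a\in P:a\not\perp X\}.$$
Regularity gives $\operatorname{cl}(XX')=\operatorname{cl}(X)$ whenever $X'\subseteq\operatorname{cl}(X)$. Thus $\operatorname{cl}(X\cup\cdot)$ is a pregeometry on $P$, with dimension $\dim(\cdot/X)$. An $m$-tuple has dimension $m$ over $X$ exactly when it realizes $p^{\otimes m}|X$. The type $p$ is *locally modular* if the localization at a point of $P$ is modular.

**Lemma 2.1.** *Suppose $p$ is not locally modular. There are a finite $C\subseteq P$, an algebraically closed $B\supseteq C$, and $b=(b_1,b_2)\in P^2$ such that, with $q=\operatorname{tp}(b/B)$:*

1. *$\operatorname{cl}(BX)=\operatorname{cl}(CX)$ for all $X$;*
2. *$b_1\notin\operatorname{cl}(C)$, $b_2\in\operatorname{cl}(Cb_1)$, and $b_1\perp_BX$ implies $b\perp_BX$;*
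3. *two independent realizations of $q$ together have dimension $4$.*

*Proof.* Fix $e\in P$. By the usual criterion for modularity, there are a finite $C\ni e$ and $b_2\in\operatorname{cl}(Cb_1)$ such that
$$b_2\notin\operatorname{cl}(ee'b_1)\quad\text{for all }e'\in\operatorname{cl}(C).\tag{$*$}$$
In particular $b_1\notin\operatorname{cl}(C)$ and $\dim(be)=3$.

Call $B\supseteq C$ *admissible* if (1) holds. Admissibility is preserved by algebraic closure and by unions of chains. Suppose $B$ is admissible, $b_1\perp_BX$ and $b\not\perp_BX$. Put $c=\operatorname{Cb}(b/BX)$, so that $b\not\perp_Bc$. We claim that $Bc$ is admissible.

Let $I$ be a Morley sequence in $\operatorname{stp}(b/BX)$, and let $I_1$ be its sequence of first coordinates. Then $I_1\perp Bc$, $I\subseteq\operatorname{cl}(CI_1)$ and $c\subseteq\operatorname{dcl}(I)$. Given $a\in P\setminus\operatorname{cl}(BZ)$, we may assume $I\perp_{Bc}Za$. Then
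$$a\notin\operatorname{cl}(BZI_1)=\operatorname{cl}(BZI)\supseteq\operatorname{cl}(BZc),$$
which proves the claim. By local character, repeating this step produces an algebraically closed $B$ satisfying (1) and (2).

Suppose (3) fails, and let $b=b^1,b^2,\dots$ be a Morley sequence in $q$. Then
$$k-1\le\dim(b^2\dots b^k/be)\le\dim(b^2\dots b^k/b)\le k-1.$$
Since $e\notin\operatorname{cl}(b)$, it follows that $e\notin\operatorname{cl}(b^1\dots b^k)$ for every $k$. So $e\perp c$, where now $c=\operatorname{Cb}(q)$.

Thus $e\equiv_cb_1$, and we can choose $e'$ with $ee'\equiv_cb$ and $e'\perp_{ce}Bb$. As $b\perp_cB$, we have $b_2\in\operatorname{cl}(cb_1)$. Hence $e'\in\operatorname{cl}(ce)\subseteq\operatorname{cl}(C)$. Moreover $ee'$ and $b$ are independent realizations of the stationary type $q|c$, so $\dim(ee'b)\le3$. But $\dim(ee'b_1)=3$, contradicting $(*)$. ∎

**Lemma 2.2.** *On the set $Q$ of realizations of $q$, the equivalence relation*
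$$E(x,y)\iff\operatorname{cl}(x)=\operatorname{cl}(y)$$
*is both relatively open and closed over $B$.*

*Proof.* All elements of $Q$ have dimension $2$. So $E(x,y)$ says that $y_1,y_2\in\operatorname{cl}(x)$, which is open by (F2).

Let $C'\subseteq C$ be a basis of $C$ over $b$, and hence over every $x\in Q$. The condition
$$\Theta(x,y):\qquad\dim(C'/xy)=|C'|$$
is closed by (F2), and $E$ implies it. Conversely, if $\Theta(x,y)$ holds, then by (1) and (2)
$$\dim(y/x)=\dim(y/xC')=\dim(y/xC)=\dim(y/xB)\le1.$$
If this dimension were $1$, we would have $y_1\notin\operatorname{cl}(xB)$. Then $y\perp_Bx$ by (2), and $\dim(y/x)=2$ by (3). So the dimension is $0$, and $E(x,y)$ holds. ∎

*Proof of Theorem A(1).* Apply Lemma 1.1(b) to $E$. The resulting type $f(q)$ is discrete and stationary. It is non-algebraic by (3). Hence $f(b)\not\perp_Bb$, and (2) gives $f(b)\not\perp_Bb_1$. So $f(q)$ is non-orthogonal to $p$.

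To check regularity, suppose $f(b)\not\perp_BX$, where $X\supseteq B$. By (2), $b\subseteq\operatorname{cl}(X)$. Any realization of $f(q)|X$ is $f(b')$ for some $b'\models q|X$. We have $b_1'\notin\operatorname{cl}(X)=\operatorname{cl}(Xb)$, so $b'\perp_BXb$. Thus $f(b')\perp_Xf(b)$. ∎

If $p$ is minimal, then so are $q$ and $f(q)$. This proves the first sentence of Theorem B.

**Corollary 2.3.** *A minimal type is locally modular if and only if it is one-based. In particular, local modularity of minimal types is invariant under non-orthogonality.*

*Proof.* Suppose $p$ is one-based but not locally modular. In Lemma 2.1 we then have $\operatorname{Cb}(q)\subseteq\operatorname{acl}(b)$. A second independent realization therefore has dimension $1$ over $b$, contradicting (3).

Conversely, name a point of $P$, so that the pregeometry is modular. Given a finite tuple $a$ from $P$ and a set $B$, take a Morley sequence $I$ in $\operatorname{stp}(a/B)$ with $a\perp_BI$. By modularity, $a$ and $I$ are independent over $\operatorname{cl}(a)\cap\operatorname{cl}(I)$. So $\operatorname{Cb}(a/B)=\operatorname{Cb}(a/I)\subseteq\operatorname{acl}(a)$. Lemma 1.2(a) finishes the proof. ∎

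## 3. Finite rank

A *chart* is a set $Y=f(V)$ with $\{0,1\}$-valued metric, where $V$ is open in some sort and $f$ is definable. For open $V'\subseteq V$,
$$f(V')=Y\cap\{y:\exists x\in V'\ d(fx,y)<1/2\}$$
is relatively open in $Y$. Hence each type in $Y^n$ has a basis of relative neighbourhoods that are closed sets. Projections $Y^{n+1}\to Y^n$ are open, because we can quantify over $V$. A closed subset of $Y^n$ is finite or unbounded. In this section neighbourhoods are relative to $Y^n$.

**Proposition 3.1.** *Let $Y$ be a chart whose elements have finite rank, and let $p$ be a minimal type in $Y$ that is not locally modular. Then $Y$ contains a definable strongly minimal set non-orthogonal to $p$.*

*Proof.* We adapt Buechler's method [Bu, Pi].

**Step 1: some minimal type in $Y$ non-orthogonal to $p$ has a neighbourhood whose elements have rank at most one.**

Suppose not. Since $p$ is non-trivial, over a suitable model $M$ it has three pairwise independent but dependent realizations. By compactness, their type has an open neighbourhood $R\subseteq Y^3$ in which any two coordinates leave finitely many choices for the third.

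Let $W$ be any open neighbourhood of $p$ over $M$. Consider the set of $a\in Y$ such that, for $b\models p|Ma$, there is $c\in W$ with $R(a,b,c)$. By (F2) this is an open neighbourhood of $p$, so it contains some $a$ with $U(a/M)\ge2$. For corresponding $b,c$,
$$U(c/M)\ge U(c/Mb)=U(a/Mb)\ge2,$$
while $c$ is interalgebraic with $b$ over $Ma$. Thus $\operatorname{stp}(c/Ma)$ is a minimal type in $W$ that is non-orthogonal to $p$ and forks over $M$.

By Corollary 2.3 we can repeat this with the new type. Since forking is open, we obtain increasing models $M_i$ and decreasing nonempty closed sets $W_i\subseteq Y$ such that every element of $W_{i+1}$ forks with $M_{i+1}$ over $M_i$. An element of $\bigcap W_i$ cannot have finite rank, a contradiction.

We may therefore assume that $p$ has such a neighbourhood $W$, and we name its parameters.

**Step 2: a two-dimensional family of curves.**

Take $q$ from Lemma 2.1 and a Morley sequence $(b^i)$ in it. Since $\dim(b^1\dots b^m)\le m+|C|$, there is a largest $k\ge2$ with $\dim(b^1\dots b^k)=2k$. Then $b^{k+1}$ has rank one over $b^1\dots b^k$, so $\operatorname{Cb}(q)\subseteq\operatorname{acl}(b^1\dots b^k)$. By indiscernibility, $b^1_1,b^2,\dots,b^{k+1}$ has dimension $2k+1$.

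Name $\operatorname{acl}(b^1_1,b^2_1,b^3,\dots,b^k)$. Put $u=(b^1_2,b^2_2)$ and $b=b^{k+1}$. Let $c$ enumerate $\operatorname{acl}(u)$, and replace $q$ by the parallel type $\operatorname{tp}(b/c)$. Now
$$U(c)=U(b)=2,\qquad U(b/c)=1,\qquad u\subseteq\operatorname{acl}(\operatorname{Cb}(q)).$$
Choose a closed neighbourhood $X_c\subseteq W^2$ of $q$ all of whose elements fork with $c$. Every $x\in X_c$ that is not algebraic over $c$ has $U(x)=2$ and $U(x/c)=1$.

**Step 3: after shrinking $X_c$, every such $x$ satisfies $u\subseteq\operatorname{acl}(\operatorname{Cb}(x/c))$.**

Suppose $x$ is a counterexample. Take infinitely many conjugates $c^j$ of $c$ over $\operatorname{Cb}(x/c)$ whose subtuples $u^j$ are distinct. The global non-forking extension of $\operatorname{tp}(x/c)$ concentrates on every $X_{c^j}$, so $\bigcap_jX_{c^j}$ is infinite.

Distinctness is a closed condition in $Y$. So if every neighbourhood contains a counterexample, compactness gives arbitrarily many conjugates $c^j$ of $c$, with distinct $u^j$, whose types $q_{c^j}$ have infinitely many common realizations. These minimal types are then parallel. Hence all $u^j$ lie in $\operatorname{acl}(\operatorname{Cb}(q_{c^0}))$, a contradiction.

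**Step 4: $X_c$ contains finitely many non-algebraic types over $c$.**

Let $x\in X_c$ be non-algebraic over $c$, so that $U(c/x)=1$. Let $c^*$ be an independent copy of $c$ over $\operatorname{acl}(x)$. If $x\notin\operatorname{acl}(cc^*)$, then
$$\operatorname{Cb}(x/c)=\operatorname{Cb}(x/c^*)\subseteq\operatorname{acl}(c)\cap\operatorname{acl}(c^*)\subseteq\operatorname{acl}(x).$$
By Step 3 this contradicts $U(c/x)=1$. So $U(cc^*)=U(xcc^*)=4$, and $c\perp c^*$.

Fix one independent copy $c'$ of $c$. By stationarity, every non-algebraic type over $c$ in $X_c$ is realized in $X_c\cap X_{c'}$. This closed set is finite. Indeed, an element $x$ of it outside $\operatorname{acl}(cc')$ would satisfy
$$\operatorname{Cb}(x/cc')\subseteq\operatorname{acl}(c)\cap\operatorname{acl}(c')=\operatorname{acl}(\emptyset),$$
whereas $x$ forks with $c$.

**Step 5.** Shrink $X_c$ so that $q$ is its only non-algebraic type, and let $Z$ be its first projection. This is a closed neighbourhood of $p|c$ containing no other non-algebraic type. Its remaining points belong to $c$ and are isolated in $Y$. So $Z$ is relatively open, say $Z=f(V')$ with $V'$ open.

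Each set $\{y:d(y,Z)<\varepsilon\}$ is then open. As $Z$ is closed, it is definable. It has a unique non-algebraic global type, so it is strongly minimal. ∎

*Proof of Theorem A(2).* Section 2 puts a minimal type non-orthogonal to $p$ in a chart $Y=f(V)$. The sort containing $V$ is the image of a countable product of real sorts under a definable map $g$. Since $g^{-1}(V)$ is metrically open and $Y$ is discrete, each value $f(g(z))\in Y$ is determined by finitely many coordinates of $z$. So the elements of $Y$ have finite rank, and Proposition 3.1 gives a strongly minimal set $Z$.

Name the parameters of $Z$. Write a tuple from $Z$ as $a'a''$, where $a'$ is a basis and $a''$ has $m$ conjugates over $a'$. In some neighbourhood of its type in $Z^n$, each value of the first block has at most $m$ extensions. This neighbourhood isolates the type among those of at least the same dimension.

The type spaces of the $Z^n$ are therefore scattered, hence totally disconnected. So $\{0,1\}$-valued formulas generate the induced structure, which is thus classical. The last assertion of the theorem follows from Corollary 2.3 and Lemma 1.2(c). ∎

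## 4. One-based groups

*Proof of Theorem C(1).* We use the generic translation argument of [HP]. Suppose $G$ is one-based, and let $q$ be a global type in $G^n$, definable over a model $M$. Take $a\models q|M$ and $g$ generic in $G^n$ over $Ma$. Put $b=ga$, so that $b\perp Ma$.

The type $gq$ is the global non-forking extension of $\operatorname{stp}(b/Mg)$, so it is definable over $\operatorname{acl}(b)$. Hence
$$r=a^{-1}q=b^{-1}(gq)$$
is definable both over $Ma$ and over $\operatorname{acl}(b)$. It is therefore definable over $\operatorname{acl}(\emptyset)$.

It follows that $a'^{-1}q=r$ for every $a'\models q|M$. Thus $a^{-1}a'$ lies in the left stabilizer $H$ of $r$, and $q$ concentrates on $aH$. So $r$ concentrates on its own stabilizer. Consequently $H$ is connected, $r$ is its generic type, and $q=ar$.

Conversely, suppose the global non-forking extension of $\operatorname{stp}(a/B)$ is generic in a coset of such an $H$. That coset is $\operatorname{acl}(B)$-invariant, so it is $aH$. Hence $\operatorname{Cb}(a/B)\subseteq\operatorname{acl}(a)$.

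Applying the first part to generic types shows that every connected subgroup of $G^n$ is type-definable over $\operatorname{acl}(\emptyset)$. This includes the graph of conjugation by any $g\in G$ on $G^{00}$. So $g^{-1}g'$ centralizes $G^{00}$ whenever $g,g'$ have the same strong type. Every element of $G^{00}$ has this form, so $G^{00}$ is abelian.

If $G$ is a discrete sort, the centralizer of $G^{00}$ is clopen, by definability of the generic type of $G^{00}$. The centre of this centralizer is clopen and contains $G^{00}$, so it has finite index. ∎

## 5. Essentially continuous geometries

**Proposition 5.1.** *A non-trivial locally modular minimal type $p$ is non-orthogonal to the generic type of a connected type-definable group of rank one.*

*Proof.* We follow Hrushovski's strategy [Hr1, Pi]. Name a model $M$ over which $p$ has pairwise independent but dependent realizations $x_1,x_2,x_3$. Write $\bar x_i=\operatorname{acl}(x_i)$.

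**Step 1: an automorphism $\sigma$ fixing $\bar x_1\bar x_2$ pointwise preserves $\bar x_3$.**

Take $t\models p|x_1x_2$ and $y_1$ with $x_1ty_1\equiv x_1x_2x_3$. Then $y_1\perp x_1x_2$ and $y_1\perp x_2t$. The pairs $x_3y_1$ and $x_2t$ have rank two each and rank three together. By one-basedness there is a non-algebraic
$$y_2\in\operatorname{acl}(x_3y_1)\cap\operatorname{acl}(x_2t).$$
Since $y_2\notin\operatorname{acl}(y_1)$, we have $x_3\in\operatorname{acl}(y_1y_2)$. It suffices to show that $x_3'=\sigma x_3$ has the same type as $x_3$ over $y_1y_2$. For then $x_3'\in\operatorname{acl}(x_3y_1)\cap\operatorname{acl}(x_1x_2)=\bar x_3$.

Suppose that
$$|\varphi(x_3,y_1,y_2)-\varphi(x_3',y_1,y_2)|>\delta>0.$$
Choose $\varepsilon$ so that moving the last two arguments by at most $2\varepsilon$ changes $\varphi$ by less than $\delta$. For $i=1,2$ we have $y_i\in\operatorname{acl}(x_it)$. So $\operatorname{tp}(x_ity_i)$ has an open neighbourhood $\theta_i$ such that no fibre $\theta_i(x_i,t',\cdot)$ contains an infinite $\varepsilon$-separated set.

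By (F2), there are $t'\in M$ and $y_1',y_2'$ satisfying both $\theta_i(x_i,t',y_i')$ and the displayed inequality. A Morley sequence in $\operatorname{tp}(y_i'/\bar x_i)$ lies in one fibre, so its constant pairwise distance is less than $\varepsilon$. Any two realizations of this type are then within $2\varepsilon$, by comparison with a third independent of both. In particular $d(y_i',\sigma y_i')<2\varepsilon$. But $\varphi(x_3,y_1',y_2')=\varphi(x_3',\sigma y_1',\sigma y_2')$, a contradiction.

**Step 2: replacing algebraicity by definability.**

For $\{i,j,k\}=\{1,2,3\}$ put $\tilde x_i=\bar x_i\cap\operatorname{dcl}(\bar x_j\bar x_k)$. By Step 1 and symmetry, the orbit over $\bar x_j\bar x_k$ of a finite tuple from $\bar x_i$ is a compact set of tuples from $\bar x_i$. Its canonical parameter lies in $\tilde x_i$. Hence $\operatorname{acl}(\tilde x_i)=\bar x_i$ and
$$\operatorname{tp}(\bar x_i/\tilde x_i)\vdash\operatorname{tp}(\bar x_i/\bar x_j\bar x_k).$$

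Let $\sigma$ fix $\tilde x_1\tilde x_2$. For $i=1,2$ choose an automorphism $\tau_i$ that agrees with $\sigma$ on $\bar x_i$ and fixes the other two sets $\bar x_j$. Then $\sigma^{-1}\tau_1\tau_2$ fixes $\bar x_1\bar x_2$, and hence $\tilde x_3$. So $\sigma$ fixes $\tilde x_3$.

Thus each $\tilde x_i$ is definable over the other two. Definable closure has countable character, so we can choose non-algebraic countable subtuples $a,x,y$ of $\tilde x_1,\tilde x_2,\tilde x_3$ with the same property. These are pairwise independent one-based imaginaries of rank one.

**Step 3: germs.**

Each realization $a'$ of $\operatorname{tp}(a)$ gives the germ $f_{a'}$ of an invertible definable function from $\operatorname{tp}(x)$ to $\operatorname{tp}(y)$. Identify an invertible germ $g$, between any two of these types, with the canonical base of the type of $(z,g(z))$ for generic $z$. One-basedness gives $g\subseteq\operatorname{acl}(z,g(z))$, so $U(g)\le1$. The germ $f_a$ is non-algebraic because $xy\not\perp a$. So the set $F$ of germs $f_{a'}$ is the set of realizations of a minimal type.

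For independent $f,f'\in F$, the germ $s=f^{-1}f'$ is not algebraic over $f$. Hence it has rank one and is independent of $f$. Let $S$ be the set of realizations of $\operatorname{tp}(s)$, and note that $S=S^{-1}$. By stationarity, if $s\in S$ and $f\in F$ is generic over a set containing $s$, then $fs$ belongs to $F$ and is generic over that set.

Let $G$ be the group of germs generated by $S$. By induction on word length, $fg\in F$ whenever $g\in G$ and $f\in F$ is generic over $g$. So $G\subseteq F^{-1}F$. Inserting a generic element of $F$ shows that $F^{-1}F\subseteq SS$, so $G=F^{-1}F$. If $g\in G$ is non-algebraic and $f$ is generic over it, then $f$ and $fg$ are independent, so $g\in S$.

Thus $G$ is parametrized by pairs of realizations of $\operatorname{tp}(a)$. By (F2), the pseudometric $d(g(z),h(z))$, for generic $z$, is given by a formula on this closed set, and the graph of composition is closed. Lemma 1.1(a) makes $G$ a type-definable group. Its only non-algebraic type is $\operatorname{tp}(s)$, which is minimal and non-orthogonal to $p$. ∎

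In a countable strongly minimal theory this group is definable, since all type-definable groups in $\aleph_0$-stable theories are [BY2].

*Proof of Theorem B.* Let $p$ be essentially continuous and non-trivial. It is locally modular by Section 2. Take $G$ from Proposition 5.1, over the named model $M$. It is one-based and connected, hence abelian.

**Topology.** Put $G_0=G(M)$. A sufficiently small closed ball about $0$ misses the generic type, so it is compact and contained in $G_0$. Thus $G$ is locally compact, and $G_0$ is a metrically open subgroup.

Let $G^\circ$ be the topological identity component. If it were compact, van Dantzig's theorem would give a compact, metrically open subgroup $K'\subseteq G_0$. The relation $x-y\in K'$ would be relatively clopen over $M$. Lemma 1.1(b) would then give a discrete minimal quotient of the generic type, contrary to hypothesis. So by the structure theorem for connected locally compact abelian groups [HR], $G^\circ\cong\mathbb R^n\times K$ with $K$ compact and $n\ge1$.

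**The division ring.** Let $\mathcal H$ consist of the $M$-type-definable subgroups $H\le G^2$ whose first projection is onto $G$ with bounded kernel. Viewed as a set of multivalued maps, $\mathcal H$ is closed under sums, negatives and composition. Each $H\in\mathcal H$ induces an endomorphism $\lambda_H$ of $G/G_0$.

The second projection of $H$ either has bounded image, in which case $\lambda_H=0$, or is onto with bounded kernel. In the latter case the transpose of $H$ gives an inverse. So the $\lambda_H$ form a division ring $D$.

Let $a_1,\dots,a_m\in G$ be independent generics and let $b\in G\cap\operatorname{acl}(\bar a)$. By Theorem C(1), $(\bar a,b)$ is generic in an $M$-type-definable coset of some $J\le G^{m+1}$. The group $J$ projects onto $G^m$ with bounded kernel, and the fibre of the coset over $0$ lies in $G_0$. Restricting $J$ to the $m$ coordinate axes gives $H_i\in\mathcal H$ with $b=\sum\lambda_{H_i}a_i$ in $G/G_0$. Conversely, every such linear combination is algebraic over $\bar a$. So dependence is linear dependence over $D$.

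**The real representation.** For $H\in\mathcal H$, the first projection $H\to G$ is proper by (F3). It is therefore a quotient map with compact kernel, and maps $H^\circ$ onto $G^\circ$. The image of $H\cap(G^\circ)^2$ in $(G^\circ/K)^2=(\mathbb R^n)^2$ is thus a closed subgroup projecting onto the first factor with compact, hence trivial, kernel. So it is the graph of a linear map $\tau_H$.

Every point of $G^\circ$ has an $H$-image in $G^\circ$, so $H\mapsto\tau_H$ respects sums, negatives and composition. If $\lambda_H=0$, the second projection of $H$ has compact image, and $\tau_H=0$. Thus $\lambda_H\mapsto\tau_H$ is a well-defined unital homomorphism $D\to M_n(\mathbb R)$. It is injective because $D$ is a division ring.

**The converse.** First, a minimal type whose set of realizations has non-compact connected components is essentially continuous. Suppose that a generic realization $a$ is interalgebraic over $B$ with some $e$ whose type over $B$ is discrete. Sufficiently close realizations of a minimal type are interalgebraic, so the whole component of $a$ is generic over $B$. By compactness, the finite set of conjugates of $e$ over $Ba$ is a locally constant function of $a$. Its level set through $a$ is type-definable and algebraic over $Be$, hence compact. This level set contains the component of $a$, a contradiction.

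Now let $D\subseteq M_n(\mathbb R)$ be a division subring. Consider $\mathbb R^n$ as a $D$-vector space with metric $\min(1,\|x-y\|)$. Balls about $0$ of radius less than $1$ have compact closure, so they do not grow in elementary extensions. In such an extension, $d(x,y)=1$ unless $x-y\in\mathbb R^n$. Every $D$-linear bijection fixing $\mathbb R^n$ pointwise is therefore an automorphism. So the theory is strongly minimal, and algebraic closure over $\mathbb R^n$ is linear span. The connected components are the cosets of $\mathbb R^n$, so the generic type is essentially continuous.

Finally, a division subring of $M_n(\mathbb R)$ satisfies a polynomial identity, so it is finite-dimensional over its centre by Kaplansky's theorem. Conversely, if $D$ satisfies the conditions in the theorem, its centre $F$ embeds in $\mathbb C$. Then $D\subseteq D\otimes_F\mathbb C\cong M_k(\mathbb C)\subseteq M_{2k}(\mathbb R)$. ∎

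## 6. Locally compact abelian structures

Let $A$ be an LCA structure. In its monster model, each $\pi:A^n\to L$ extends to a map into $L\cup\{\infty\}$, determined by the predicates $\psi\circ\pi$. If $\pi(a)\ne\infty$, then $\pi(a+b)=\pi(a)+\pi(b)$, with $\ell+\infty=\infty$.

Start with the given homomorphisms, the trivial one, and the identity map to the discrete group $A$. Let $\Pi$ be their closure under three operations:

- precomposition with integer linear maps;
- pairing, $(\pi_1,\pi_2):A^n\to L_1\times L_2$;
- projection: given $\pi(x,y)$, let $N=\overline{\pi(0\times A)}$ and $\pi'(x)=\pi(x,0)+N\in L/N$.

For $\psi\in C_c(L)$ with $\psi\ge0$, put $\psi^N(\ell+N)=\sup_{k\in N}\psi(\ell+k)$. Then
$$\sup_y\psi(\pi(x,y))=\psi^N(\pi'(x)).$$
Every nonnegative function in $C_c(L/N)$ has the form $\psi^N$. So projection adds no new predicates, and neither do the other two operations. Apply the identity to all $\psi$ with $\psi(\ell)=\max\psi=1$. By saturation, for $\ell\in L$,
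$$\exists y\ \pi(a,y)=\ell\quad\iff\quad\pi'(a)=\ell+N.\tag{6.1}$$

**Proposition 6.1.** *Every formula of $A$ is a uniform limit of finite sums of functions $\psi\circ\pi$, with $\pi\in\Pi$ and $\psi\in C_c(L_\pi)$.*

*Proof.* We use the Baur–Monk counting argument, as in [CP]. By Stone–Weierstrass, it suffices to show that agreement on all $\pi\in\Pi$ has the back-and-forth property.

Let $a,b$ agree, and let $c$ be an element. By saturation and pairing, it suffices to treat one condition $\pi_0(a,c)=\ell\ne\infty$ and finitely many conditions $\pi_i(a,c)=\infty$, for $1\le i\le k$. For $z\in\{a,b\}$ put
$$X_0^z=\{y:\pi_0(z,y)=\ell\},\qquad X_i^z=\{y:\pi_i(z,y)\ne\infty\}.$$
Each $X_i^z$ is empty or a coset of a subgroup $H_i$ that does not depend on $z$. By pairing and (6.1), whether $X_0^z\cap\bigcap_{i\in\Delta}X_i^z$ is empty does not depend on $z$, for any $\Delta\subseteq\{1,\dots,k\}$.

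Suppose $X_0^b\subseteq\bigcup_{i\ge1}X_i^b$. By Neumann's lemma, the covering survives discarding all $i$ with $[H_0:H_0\cap H_i]$ infinite. Count cosets of the intersection of $H_0$ with the remaining $H_i$. Inclusion–exclusion shows that the same covering holds for $a$. The element $c$ contradicts this. ∎

*Proof of Theorem C(2).* Let $a$ be a finite tuple, $M$ a model, and $\pi(x,y)\in\Pi$. Either $\pi(a,b)=\infty$ for all $b\in M$, or $\pi(a,b_0)=\ell\ne\infty$ for some $b_0\in M$. In the second case
$$\pi(a,y)=\ell+\pi(0,y-b_0)\quad\text{for all }y.$$
So $\operatorname{tp}(a/M)$ is definable. Its definition for $\psi\circ\pi$ is either zero or the formula $\psi(\pi(a,y))$ itself. By Proposition 6.1 the theory is stable and $\operatorname{Cb}(a/M)\subseteq\operatorname{dcl}(a)$. ∎

For the converse we construct locally compact quotients. Write $\Sigma_mX$ for the $m$-fold sumset of $X$.

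**Lemma 6.2.** *Let $\Gamma$ be a definable abelian group in a stable theory, over a model $M$. Suppose that:*

(i) *there is no infinite descending chain of connected $M$-type-definable subgroups;*

(ii) *for some $N$, whenever $Q\subseteq\Gamma$ is the set of realizations of a type over $M$, there is a connected $M$-type-definable subgroup $K$ with $Q-Q\subseteq K\subseteq\Sigma_N(Q-Q)$.*

*Let $H$ be a connected $M$-type-definable subgroup, and let $O$ be the union of its $M$-invariant cosets. Then $L=O/H$ is a locally compact group in which $\Gamma(M)$ has dense image. If $\pi_H:O\to L$ is the quotient map and $\psi\in C_0(L)$, then $\psi\circ\pi_H$, extended by zero, is a formula over $M$.*

*Proof.* A *neighbourhood* here is a symmetric closed set containing an open set that contains $H$, all over $M$. By compactness, for each $m$ the sets $\Sigma_mU$ have intersection $H$, and every neighbourhood contains one of them.

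We claim that some neighbourhood meets only boundedly many cosets of $H$. Otherwise every neighbourhood contains a type over $M$ meeting more than one coset. By (ii), every neighbourhood then contains a connected $M$-type-definable subgroup not contained in $H$. Choose such subgroups $K_i$ and neighbourhoods $U_i$ with
$$K_i\subseteq U_i,\qquad\Sigma_2U_{i+1}\subseteq U_i,\qquad K_i\not\subseteq\Sigma_4U_{i+1}.$$
Then $K_i+\dots+K_m\subseteq\Sigma_2U_i$ for all $m\ge i$.

For fixed $i$, take a cluster point $r$ of the global generic types of these sums as $m\to\infty$. It is $M$-invariant and concentrates on $\Sigma_2U_i$. Its stabilizer is therefore an $M$-type-definable subgroup of $\Gamma$ contained in $\Sigma_4U_i$. This stabilizer contains every $K_j$ with $j\ge i$.

Let $J_i$ be the smallest $M$-type-definable subgroup containing these $K_j$. It is connected and lies in $\Sigma_4U_i$. Since $K_i\not\subseteq J_{i+1}$, the $J_i$ decrease strictly. This contradicts (i) and proves the claim.

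Fix a neighbourhood $U$ as in the claim. Each type over a model lies in one class of a bounded type-definable equivalence relation, so $U\subseteq O$. The images of the neighbourhoods $U'\subseteq U$ form a base at $0$ for a Hausdorff group topology on $L$.

If $X$ is an $M$-invariant coset, then $X+U'$ is closed over $M$. By compactness it contains an $M$-open set containing $X$. So $O$ is open, and $\pi_H$ is continuous as a function of types. Thus $\pi_H(U)$ is compact, and $L$ is locally compact.

The preimage of a compact set lies in finitely many sets $X+U$, so it is closed. Hence $\psi\circ\pi_H$, extended by zero, is continuous on the type space. Density holds because nonempty $M$-open sets meet $M$. ∎

*Proof of Theorem C(3).* Let $M$ be the given structure, $G$ its monster model and $\Gamma=G^n$. Theorem C(1) gives (ii) with $N=1$.

Suppose $J_0>J_1>\cdots$ violates (i). Each step has unbounded index. Choose increasing models $M_i\supseteq M$ and decreasing cosets $X_i$ of $J_i$, defined over $M_i$, with $X_{i+1}$ not invariant over $M_i$. An element of $\bigcap X_i$ has an infinite forking chain. So superstability gives (i).

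Let $q\ne q'$ be $n$-types over $M$. They are generic in $M$-invariant cosets $X,X'$ of connected subgroups $H,H'$. If each concentrated on the other's coset, we would have $X=X'$ and $q=q'$. So suppose $q'$ does not concentrate on $X$. Then some $\psi\circ\pi_H$ separates $q$ from $q'$. By Stone–Weierstrass these formulas generate all formulas over $M$. Thus $M$ is interdefinable with the LCA structure given by the maps $\pi_H$. ∎

*Proof of Theorem C(4).* A structure as in [CP] is an LCA structure whose targets have compact open subgroups. This property passes to all of $\Pi$. By Proposition 6.1, its formulas are approximated by sums of functions $\psi\circ\pi$, with $\psi$ supported on one coset of a compact open subgroup $K$. On $\mathbb Z^2$, such a function is almost periodic if $\pi^{-1}(K)$ has finite index. Otherwise it is supported on a rational line.

Suppose $h(m,n)=\max(0,1-|m+n\sqrt2|)$ were definable in such a structure. There would be an almost periodic $g$ with $|h-g|<1/4$ outside finitely many rational lines. Arbitrarily large squares avoid these lines and the support of $h$. Almost periodicity then gives $|g|\le1/4$ everywhere. But $\{h>1/2\}$ is infinite and meets every rational line in a finite set, a contradiction. ∎

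## 7. The integers

We use Weil's lemma [HR]: a homomorphism from $\mathbb Z$ to a locally compact group either has precompact image or is an isomorphism onto a discrete closed subgroup.

*Proof of Theorem D.* Let $G$ be the monster model of a finite rank expansion, with the integers named. Let $d$ be the rank of its generic types, which are the types of maximal rank. For stationary types $r,q$, write $r+q$ for the type of a sum of independent realizations. Then
$$U(r+q)=U(r)\ \Longrightarrow\ \text{differences of realizations of }q\text{ stabilize }r.\tag{7.1}$$
Indeed, under this hypothesis, translating the global extension of $r$ by any realization of $q$ gives the global non-forking extension of $r+q$.

**Step 1: the only connected subgroups of $G$ type-definable over $\mathbb Z$ are $0$ and $G^{00}$.**

Condition (i) of Lemma 6.2 holds by finite rank. For (ii), let $q$ be a type over $\mathbb Z$ with set of realizations $Q$, and let $r_j$ be its $j$-fold sum. For some $j\le d+1$ we have $U(r_{j+1})=U(r_j)$. By (7.1),
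$$Q-Q\subseteq\operatorname{Stab}(r_j)\subseteq\Sigma_j(Q-Q).$$
Since $q$ is a type over a model, $Q-Q$ lies in $\operatorname{Stab}(r_j)^{00}$. So (ii) holds.

For a connected $H$ type-definable over $\mathbb Z$, the lemma gives $\pi_H:\mathbb Z\to L$ with dense image. If $L$ is compact, then $O$ is clopen and contains $\mathbb Z$, so $O=G$ and $H=G^{00}$. Otherwise $\pi_H$ is an isomorphism onto a discrete group, and $H=0$.

**Step 2: for every global minimal type $p$ in $G$, some sum of $d$ conjugates of $p$ is generic.**

Choose conjugates $p_1,\dots,p_k$ such that $r=p_1+\dots+p_k$ has rank $k$, with $k$ maximal. For every conjugate $r'$ of $r$ we have $U(r'+p)=U(r')$. By (7.1), every finite intersection of conjugates of $\operatorname{Stab}(r)$ has positive rank.

Let $J$ be the connected component of such an intersection of least rank. It is the largest connected subgroup contained in all the conjugates, so it is invariant. By Step 1, $J=G^{00}$. Thus $r$ is generic and $k=d$.

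**Step 3: $G$ is one-based.**

Take a minimal type $p$ in $G$, which exists by finite rank. Suppose it is not locally modular. Since $G$ is itself a chart, Proposition 3.1 lets us assume that $p$ is the generic type of a definable strongly minimal $Z\subseteq G$.

Take conjugates $Z_1,\dots,Z_d$ as in Step 2. The clopen set $Z_1+\dots+Z_d$ contains exactly one global type of rank $d$. So the compact homogeneous space of generic types has an isolated point, and is finite. This is impossible, since for every $m$ each of the $m$ cosets of $mG$ contains a generic type.

Hence $p$ is one-based. By Step 2 and Lemma 1.2, so is a generic type, and therefore so are all its translates. Every element is a sum of two generics, so $G$ is one-based.

**Step 4: the expansion is a reduct of $\mathcal Z$.**

By Theorem C(3), it is interdefinable with an LCA structure. Consider one of its maps $\pi:\mathbb Z^n\to L$, with dense image. The group $L$ is compactly generated, so $L\cong\mathbb R^a\times\mathbb Z^b\times K$ with $K$ compact [HR].

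The real and integer coordinates of $\pi$ are real linear forms. Each character of $K$ gives a homomorphism $x\mapsto\alpha\cdot x\bmod1$, which is the projection of the form $(x,y)\mapsto\alpha\cdot x+y$. By Stone–Weierstrass, every $\psi\circ\pi$ is definable in $\mathcal Z$.

**Step 5: the converse.**

The structure $\mathcal Z$ is stable by Theorem C(2). Let $q(x)$ be a non-realized global 1-type, let $\pi(x,y)\in\Pi$, and put $\pi_1=\pi(\cdot,0)$. If $\pi_1$ is an isomorphism onto a discrete subgroup, each equation $\pi(x,b)=\ell\ne\infty$ has at most one solution. So $q$ implies $\pi(x,b)=\infty$. If $\pi_1$ has precompact image, then $\pi(x,b)=\pi_1(x)+\pi(0,b)$.

By Proposition 6.1, $q$ is therefore determined by its restriction to $\mathbb Z$. So $\mathcal Z$, and hence each of its reducts, has boundedly many non-realized global 1-types. None of these types forks over $\emptyset$, so the rank is one.

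Finally, Proposition 6.1 and Weil's lemma show that the unary formulas of $\mathcal Z$ form exactly the uniformly closed algebra $AP(\mathbb Z)+c_0(\mathbb Z)$. This gives the last assertion. ∎

## References

- [BBHU] I. Ben Yaacov, A. Berenstein, C. W. Henson, A. Usvyatsov, *Model theory for metric structures*, in Model Theory with Applications to Algebra and Analysis, vol. 2, Cambridge, 2008.
- [BHHL] E. Bouscaren, B. Hart, E. Hrushovski, M. C. Laskowski, *Non-locally modular regular types in classifiable theories*, arXiv:1910.11404.
- [BU] I. Ben Yaacov, A. Usvyatsov, *Continuous first order logic and local stability*, Trans. Amer. Math. Soc. 362 (2010).
- [BY1] I. Ben Yaacov, *Stability and stable groups in continuous logic*, J. Symbolic Logic 75 (2010).
- [BY2] I. Ben Yaacov, *Definability of groups in $\aleph_0$-stable metric structures*, J. Symbolic Logic 75 (2010).
- [Bu] S. Buechler, *The geometry of weakly minimal types*, J. Symbolic Logic 50 (1985).
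- [Ch] N. Chavarria, *Some Results in Continuous Logic*, PhD thesis, University of Notre Dame, 2023.
- [CP] N. Chavarria, A. Pillay, *On pp-elimination and stability in a continuous setting*, Ann. Pure Appl. Logic 174 (2023). Problem numbers follow arXiv:2107.14329.
- [CoP] G. Conant, A. Pillay, *Stable groups and expansions of $(\mathbb Z,+,0)$*, arXiv:1601.05692.
- [Ha] J. Hanson, *Strongly minimal sets and categoricity in continuous logic*, arXiv:2011.00610.
- [HP] E. Hrushovski, A. Pillay, *Weakly normal groups*, in Logic Colloquium '85, North-Holland, 1987.
- [HR] E. Hewitt, K. Ross, *Abstract Harmonic Analysis I*, Springer, §§7 and 9.
- [Hr1] E. Hrushovski, *Locally modular regular types*, in Classification Theory, Lecture Notes in Math. 1292, Springer, 1987.
- [Hr2] E. Hrushovski, *A new strongly minimal set*, Ann. Pure Appl. Logic 62 (1993).
- [Pi] A. Pillay, *Geometric Stability Theory*, Oxford, 1996.
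- [PS] D. Palacín, R. Sklinos, *On superstable expansions of free abelian groups*, Notre Dame J. Form. Log. 59 (2018).
- [Wa] F. Wagner, *Some remarks on one-basedness*, J. Symbolic Logic 69 (2004).
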